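\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\FS}{\omega_{FS}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Dh}{\mathrm{DH}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}

\begin{document}
\title{K\"ahler-Ricci flow on $\mathbb Q$-Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the normalized K\"ahler-Ricci flow on an arbitrary $\mathbb Q$-Fano variety $X$ converges to the (singular) K\"ahler-Ricci soliton on the optimal degeneration $X_\infty$ of $X$. The convergence holds in the Gromov-Hausdorff topology and is smooth on the regular part of $X_\infty$. The partial $C^0$-estimate holds along the flow. If $X$ is $\mathbf G$-spherical, then so is the limit, and it is the center of a torus $\mathbb C^*$-degeneration determined by a weighted barycenter of the moment polytope.
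\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a $\mathbb Q$-Fano variety of dimension $n$, that is, a projective variety with klt singularities and ample $-K_X$. We study the normalized K\"ahler-Ricci (KR) flow
\begin{equation}\label{kr}
\frac{\partial\omega_t}{\partial t}=-{\rm Ric}(\omega_t)+\omega_t,\qquad \omega_0\in2\pi c_1(X),
\end{equation}
where $\omega_0$ is a positive current with continuous potentials. There is a unique weak solution for all time, and it is a smooth KR flow on $X^{\reg}$ for $t>0$ \cite{ST,BG,BBEGZ}. For smooth $X$, the Hamilton-Tian (HT) conjecture \cite{Ti97} predicts the following behavior:

{\it As $t\to\infty$, the metrics $\omega_t$ subconverge in the Gromov-Hausdorff topology to a KR soliton with singularities in real codimension at least $4$, and the convergence is smooth away from these singularities.}

Tian-Zhang \cite{TZh} settled it for $n\le3$. Bamler \cite{Bam} and Chen-Wang \cite{CW} settled it in general, and another proof is given in \cite{WZ20}. By Chen-Sun-Wang \cite{CSW}, the limit $X_\infty$ is reached from $X$ by two successive degenerations, through a $\mathbb Q$-Fano variety $\bar X_\infty$. Finer asymptotics were recently found by Lam \cite{Lam} when the limit is a smooth K\"ahler-Einstein (KE) manifold.

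The algebraic half of this picture is known for singular $X$ as well. Han-Li \cite{HL,HL2} and Blum-Liu-Xu-Zhuang \cite{BLXZ} attach to every $\mathbb Q$-Fano variety a unique two-step degeneration to a variety $X_\infty$ carrying a KR soliton $\omega_\infty$. We call $X_\infty$ the \emph{optimal degeneration} of $X$. Their construction does not involve the flow. To our knowledge, for general klt singularities the flow was only known to converge, as currents, when $X$ itself carries a KE metric or a soliton and an energy functional is proper \cite{BBEGZ,BW}.

Extending work of Tian-Zhu \cite{TZ}, Wang-Zhu \cite[Theorem 1.1]{WZ23} proved that the limit of the flow on a $\mathbf G$-spherical Fano \emph{manifold} is $\mathbf G$-spherical, and is the center of a torus $\mathbb C^*$-degeneration. They asked whether the same holds for the flow on a spherical $\mathbb Q$-Fano \emph{variety}. The missing ingredient is the convergence of the flow. We establish it without any symmetry assumption. Write $dd^c=\sqrt{-1}\partial\bar\partial$.

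\begin{thm}\label{main}
Let $\omega_t$ be any solution of \eqref{kr} on a $\mathbb Q$-Fano variety $X$. Then there are an integer $l$ and embeddings $\Phi_t:X\to\mathbb P^N$, given by $L^2$-orthonormal bases of $H^0(X,-lK_X)$, with the following properties. Put $\FS=l^{-1}dd^c\log|z|^2$.
\begin{enumerate}
\item Write $\omega_t=\Phi_t^*\FS+dd^c\varphi_t$ and $\omega_t-{\rm Ric}(\omega_t)=dd^cu_t$. There is a constant $C$ such that for all $t\ge1$,
$$\osc\varphi_t\le C,\qquad \osc u_t\le C,\qquad \Phi_t^*\FS\le C\omega_t .$$
\item As $t\to\infty$, $\Phi_t(X)$ converges to $X_\infty$ in the Hilbert scheme, and $\omega_t$ converges to $\omega_\infty$ smoothly on compact subsets of $X_\infty^{\reg}$.
\item The metric completions of $(X^{\reg},\omega_t)$, $t\geq1$, are compact. They converge in the Gromov-Hausdorff topology to the metric completion of $(X_\infty^{\reg},\omega_\infty)$.
\end{enumerate}
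\end{thm}

The first two bounds in (1) are Tian's partial $C^0$-estimate and Perelman's bound for the Ricci potential.

\begin{rem}
The completion in (3) is known to be homeomorphic to $X_\infty$ when $X$ is smooth \cite{CW,WZ20}. By Guo-Song-Sturm \cite{GSS}, this is also true when $\omega_\infty$ is KE, that is, when $X$ is K-semistable. We do not prove this homeomorphism in the remaining cases, nor do we estimate the Hausdorff dimension of the singular set of the completion.
\end{rem}

If $X$ carries a soliton, then $X_\infty\cong X$. So the convergence theorem of \cite{TZZZ,DS} has the following singular version.

\begin{cor}
If a $\mathbb Q$-Fano variety admits a KR soliton, then every solution of \eqref{kr} converges to it in the sense of Theorem \ref{main}.
\end{cor}

Now let $X$ be spherical under a connected reductive group $\mathbf G$. We use the notation of \cite{WZ23}: $\Sigma$ is the set of spherical roots, $\mathcal V_{\mathbb R}=\{\Lambda\mid\Lambda(\gamma)\le0,\ \forall\gamma\in\Sigma\}$ is the valuation cone, $\Delta_+$ is the moment polytope of $-K_X$, $\pi(y)dy$ is its Duistermaat-Heckman measure, and $\kappa_P$ is the weight of the canonical Borel semi-invariant section of $-K_X$. Let $\Lambda_0$ be the minimizer of $\int_{\Delta_+}e^{\Lambda(\kappa_P-y)}\pi\,dy$ on $\mathcal V_{\mathbb R}$. Let $\mathbf b$ be the barycenter of $\Delta_+$ for the measure $e^{\Lambda_0(\kappa_P-y)}\pi\,dy$. The next theorem answers the question of Wang-Zhu.

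\begin{thm}\label{sph}
Let $X$ be a $\mathbf G$-spherical $\mathbb Q$-Fano variety. Then $\mathbf b-\kappa_P=\sum_{\gamma\in\Sigma}c_\gamma\gamma$ with all $c_\gamma\ge0$. Every solution of \eqref{kr} converges, in the sense of Theorem \ref{main}, to a KR soliton on a $\mathbf G$-spherical $\mathbb Q$-Fano variety $X_\infty$ with spherical roots $\Sigma_\infty=\{\gamma\mid c_\gamma>0\}$. Moreover, $X_\infty$ is the center of the torus $\mathbb C^*$-degeneration of $X$ induced by any integral $\tilde\Lambda\in\mathcal V_{\mathbb R}$ with $\Sigma\cap\tilde\Lambda^\perp=\Sigma_\infty$.
\end{thm}

The algebraic description of $X_\infty$ here is a short consequence of \cite{Del,LL,LLW}. The new point is that it is the limit of the flow.

We now sketch the proof of Theorem \ref{main}. It uses neither Perelman's estimates nor Cheeger-Colding theory. We take $(X_\infty,\omega_\infty)$ from \cite{BLXZ} and prove compactness only near this soliton. The main step (Proposition \ref{key}) shows that a metric with almost minimal $H$-functional cannot lie on the boundary of a suitable neighborhood of the soliton. We then construct one such metric inside the neighborhood and deform the initial metric. This continuity argument is modeled on Tian-Zhang-Zhang-Zhu \cite{TZZZ}. For the Gromov-Hausdorff convergence, we rule out short paths near the singular set by a gradient estimate for the heat equation along the singular flow (Proposition \ref{heat}).

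Section 2 treats the flow on a fixed variety. Section 3 studies the degenerations of $X$ close to $X_\infty$. Parts (1) and (2) of Theorem \ref{main} are proved in Section 4, part (3) in Section 5, and Theorem \ref{sph} in Section 6.

\section{$H$-functional along the weak flow}

In this section, we prove a maximum principle on the regular locus and two properties of the $H$-functional.

\subsection{Weak K\"ahler-Ricci flow}
Let $Y$ be a $\mathbb Q$-Fano variety. We write metrics on $-K_Y$ additively. A bounded psh metric $\phi$ has curvature $\omega_\phi=dd^c\phi$ and defines a finite measure $e^{-\phi}$. With $V=\int\omega_\phi^n$, put
$$\MA(\phi)=\frac{\omega_\phi^n}V,\quad L(\phi)=-\log\int e^{-\phi},\quad \mu_\phi=e^{L(\phi)-\phi},\quad H(\phi)=\Ent(\mu_\phi|\MA(\phi)).$$
Here $\Ent(\mu|\nu)=\int\log(\mu/\nu)\,\mu\in[0,\infty]$, and integrals are taken over $Y^{\reg}$.

Pluripotential theory is always applied on a log resolution which is an isomorphism over $Y^{\reg}$. Fix a K\"ahler form $\tilde\omega$ on it. Let $\rho=\log|s|^2\le-1$, where $s$ cuts out the reduced exceptional divisor; we take $\rho=-1$ if $Y$ is smooth. By the Chern-Levine-Nirenberg inequality, $\int|\rho|\MA(\phi)$ is bounded for uniformly bounded $\phi$. Hence these measures have uniformly small mass near the singular set.

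In terms of metrics on $-K_X$, the flow \eqref{kr} is
\begin{equation}\label{flow}
\dot\phi_t=u_t:=\log\big(\MA(\phi_t)/\mu_{\phi_t}\big).
\end{equation}
Write $\Delta={\rm tr}_{\omega_t}dd^c$ and $\Box=\partial_t-\Delta$. Where $u$ is bounded, we have
\begin{equation}\label{evol}
\dot L=-H,\qquad \dot\mu=-(u+H)\mu,\qquad \Box u=u+H,\qquad \partial_t\MA=(\Delta u)\MA.
\end{equation}

\begin{prop}[\cite{ST,BG,BBEGZ}]\label{weak}
For a continuous psh metric $\phi_0$, \eqref{flow} has a unique solution which is bounded on each $X\times[0,T]$, continuous on $X^{\reg}\times[0,\infty)$, and smooth with $\omega_t>0$ on $X^{\reg}\times(0,\infty)$. Moreover:
\begin{enumerate}
\item $\phi_t$ depends continuously on $\phi_0$ in the sup norm, locally uniformly in $t$;
\item $\Delta u\le n/(1-e^{-t})$;
\item on each $[a,b]\subset(0,\infty)$, $u$ is bounded and $\omega_t\ge ce^{M\rho}\tilde\omega$ for some $c,M>0$.
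\end{enumerate}
\end{prop}

We recall how (1)--(3) come out of the construction. Up to a function of time, the solution is a limit of smooth flows $\dot\varphi=\log((\theta_\delta+dd^c\varphi)^n/\Omega_\delta)+\varphi$ on the resolution, with $\theta_\delta$ and $\Omega_\delta$ independent of $t$. The maximum principle gives (1). It also gives (2), since $y=\Delta\dot\varphi=\ddot\varphi-\dot\varphi$ satisfies $\Box y\le y-y^2/n$. For a function of one variable,
\begin{equation}\label{semi}
|\varphi|\le C,\ \ \ddot\varphi\le\dot\varphi+C\ \text{ on }(a,b)\quad\Longrightarrow\quad|\dot\varphi|\le C'\ \text{ on compact subintervals},
\end{equation}
because $e^{-t}(\dot\varphi+C)$ is non-increasing. So $u$ is bounded. The Laplacian estimate of \cite{ST,BG} bounds ${\rm tr}_{\tilde\omega}\omega_t$ by a multiple of a power of $e^{-\rho}$. Together with the bound for $u$, this gives (3).

\subsection{A maximum principle}
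Put $\chi_k=\chi(-\rho/k)$, where $0\le\chi\le1$ is smooth, $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

\begin{lem}\label{cut}
Let $\phi$ be a bounded psh metric on $-K_Y$ which is smooth and K\"ahler on $Y^{\reg}$. Then $\int|\partial\rho|^2\MA(\phi)\le C$, where $C$ depends only on $Y$ and a bound for $\phi$. In particular $\int|\partial\chi_k|^2\MA(\phi)\le Ck^{-2}$.
\end{lem}

\begin{proof}
On $Y^{\reg}$ we have $dd^c\rho=-\Theta$, where $\Theta$ is smooth on the resolution. Since $\Theta$ represents an exceptional divisor, $\int\Theta\wedge\omega_\phi^{n-1}=0$. Let $\gamma$ be a smooth function with $\gamma'(0)=0$, $0\le\gamma''\le1$, and $\gamma''$ compactly supported. Then $\gamma(\rho)-\gamma'(-\infty)\rho$ is smooth on the resolution. By Stokes' formula and the Chern-Levine-Nirenberg inequality,
$$\int\gamma''(\rho)\sqrt{-1}\partial\rho\wedge\bar\partial\rho\wedge\omega_\phi^{n-1}=\int\gamma'(\rho)\Theta\wedge\omega_\phi^{n-1}\le C\int|\rho|\,\tilde\omega\wedge\omega_\phi^{n-1}\le C'.$$
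Now let $\gamma''$ increase to $1$.
\end{proof}

Thus subsolutions of logarithmic growth do not see the singular set. An elliptic argument in this spirit appears in \cite{CCH}. In the next lemma, $L^p$ refers to the measure $\MA(\phi_t)dt$.

\begin{lem}\label{max}
Let $\phi_t$ be as in Proposition \ref{weak} and $0<a<b$. Let $w$ be smooth on $X^{\reg}\times[a,b]$ with $e^w\in L^1$. Suppose that for some $0\le\beta\in L^2$,
$$\Box w\le\min\big\{\tfrac12|\partial w|^2,\ \beta e^{-w/2}|\partial w|\big\}.$$
Then $w\le\sup w(\cdot,a)$.
\end{lem}

\begin{proof}
Assume $m=\sup w(\cdot,a)<\infty$ and take $K>m$. Let $\gamma(x)=e^{x/2}$ for $x\le K$, and continue $\gamma$ by its tangent line for $x\ge K$. Put $z=(\gamma(w)-e^{m/2})_+$. The first bound on $\Box w$ gives $\Box\gamma(w)\le0$ on $\{w<K\}$. Since $z\le e^{w/2}$, the second gives $z\Box z\le\beta|\partial z|$ almost everywhere on $\{w\ge K\}$. We integrate by parts against $\MA(\phi_t)$ and use $\Delta u\le C$ to get
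\begin{equation}\label{gron}
\frac d{dt}\int\chi_k^2z^2\le4\int z^2|\partial\chi_k|^2+\int_{\{w\ge K\}}\beta^2+C\int\chi_k^2z^2 .
\end{equation}
We have $z\le C_K(1+w_+)$, and $|\partial\rho|^2\le Ce^{-M'\rho}$ by Proposition \ref{weak}(3). Where $w\le-2M'\rho$, it follows that $z^2|\partial\chi_k|^2\le C_K|\partial\rho|^2$. Elsewhere $|\partial\rho|^2\le Ce^{w/2}$, so $z^2|\partial\chi_k|^2\le C_Ke^w$. By Lemma \ref{cut} and dominated convergence, $\iint z^2|\partial\chi_k|^2\to0$ as $k\to\infty$. Since $z(\cdot,a)=0$, \eqref{gron} yields $\int z^2\le C\iint_{\{w\ge K\}}\beta^2$ at every time, with $C$ independent of $K$. Let $K\to\infty$.
\end{proof}

\subsection{Two properties of the $H$-functional}

\begin{lem}\label{mono}
Let $\phi_t$ solve \eqref{flow} smoothly on $Y^{\reg}\times(a,b)$, with $\phi_t$ and $u_t$ bounded locally uniformly in $t$. Then $H(\phi_t)$ is non-increasing. If it is constant, then $\eta=\nabla^{1,0}u_t$ is a holomorphic vector field on $Y$ independent of $t$. In that case each $\omega_t$ is a KR soliton, and $\omega_{t+s}=\sigma_s^*\omega_t$ for the flow $\sigma_s$ of ${\rm Re}\,\eta$.
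\end{lem}

\begin{proof}
Put $g=u+H$, so that $\int g\,\mu=0$. By \eqref{evol} and $\mu=e^{-u}\MA$,
$$\frac d{dt}\int\chi_k^2u\,\mu=\int\chi_k^2\big(|\partial u|^2+g-ug\big)\mu-2{\rm Re}\int\chi_k\langle\partial\chi_k,\partial u\rangle\mu .$$
With Lemma \ref{cut}, this shows first that $|\partial u|^2$ is integrable on compact time intervals, and then that
\begin{equation}\label{dH}
H(\phi_{t_1})-H(\phi_{t_2})=\int_{t_1}^{t_2}\big(\|\partial g\|^2-\|g\|^2\big)dt .
\end{equation}
The norms are those of $L^2(\mu)$.

Fix a time with $\|\partial g\|<\infty$, and normalize $L(\phi)=0$. We argue as in \cite[Appendix C]{BBEGZ}. Give $Y^{\reg}$ a complete K\"ahler metric $\omega_c$ \cite{Dem}, and view functions as $(n,0)$-forms with values in $(-K_Y,\phi)$. Holomorphic functions on $Y^{\reg}$ are constant, so $g$ lies in the closure of the range of $\bar\partial^*$. By completeness, there are compactly supported smooth $(n,1)$-forms $\beta_k$ with $\bar\partial^*\beta_k\to g$ and $\bar\partial\beta_k\to0$. The Hodge star identifies $\beta_k$ with a vector field $v_k$ such that $\bar\partial^*\beta_k=-{\rm div}_\mu v_k$. The Bochner-Kodaira identity \cite{Ber} reads
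$$\|\bar\partial^*\beta_k\|^2+\|\bar\partial\beta_k\|_{\omega_c}^2=\int|v_k|_{\omega_\phi}^2\mu+\|\bar\partial v_k\|_{\omega_c}^2 .$$
Since $\int v_k(g)\mu\to\|g\|^2$, we obtain
$$\lim_k\Big(\int|v_k-\nabla^{1,0}g|^2_{\omega_\phi}\mu+\|\bar\partial v_k\|^2_{\omega_c}\Big)=\|\partial g\|^2-\|g\|^2 .$$
So the integrand in \eqref{dH} is non-negative, and it vanishes only if $\nabla^{1,0}u$ is holomorphic.

If $H$ is constant, then $\eta$ is holomorphic for almost all $t$, hence for all $t$. It extends to $Y$ by normality. Commuting derivatives gives $\bar\partial(\Delta u-|\partial u|^2+u)=0$. Therefore $\partial_t\eta=\nabla^{1,0}(\Delta u-|\partial u|^2+u)=0$.
\end{proof}

The next lemma combines Berndtsson's convexity theorem with a version of the principle of least action \cite{Lem}. For smooth $X$, related lower bounds for $H$ are in \cite{DS,His}.

\begin{lem}\label{action}
Let $\phi_t$, $0\le t\le T$, be uniformly bounded psh metrics on $-K_X$, continuous on $X^{\reg}\times[0,T]$ and smooth there for $t>0$. Assume that $\dot\phi$ is bounded on $[a,T]$ for each $a>0$. Let $\psi$ be a bounded psh metric and put $c=\osc(\psi-\phi_0)$. Then there is a function $f$ with $T|f|\le\|\phi_T-\phi_0\|_\infty+c$ such that the probability measure $\nu$ proportional to $e^{-f}\MA(\psi)$ satisfies
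$$\Ent(\mu_\psi|\nu)\le H(\psi)+\frac{L(\phi_T)-L(\phi_0)+c}T+\log\Big(\frac1T\int_0^T\!\!\int e^{-\dot\phi_t}\MA(\phi_t)\,dt\Big).$$
\end{lem}

\begin{proof}
Normalize $\sup(\psi-\phi_0)=0$. Let $\psi_t$, $0\le t\le T$, be the weak geodesic from $\psi$ to $\phi_T$, and let $f$ be its initial velocity. It satisfies the stated bound. Since $L(\psi_t)$ is convex \cite[Appendix C]{BBEGZ},
$$T\int f\mu_\psi\le L(\phi_T)-L(\psi)\le L(\phi_T)-L(\phi_0)+c.$$
Also $\Ent(\mu_\psi|\nu)=H(\psi)+\int f\mu_\psi+\log\int e^{-f}\MA(\psi)$. In view of the identity $e^{-x}=\int_{\mathbb R}(\lambda-x)_+e^{-\lambda}d\lambda$, it remains to prove that for every $\lambda\in\mathbb R$,
\begin{equation}\label{convex}
T\int(\lambda-f)_+\MA(\psi)\le\int_0^T\!\!\int(\lambda-\dot\phi_t)_+\MA(\phi_t)\,dt .
\end{equation}

Let $E$ be the Monge-Amp\`ere energy and $P(\phi,\phi')$ the psh envelope of $\min(\phi,\phi')$. Put $d^+(\phi,\phi')=E(\phi)-E(P(\phi,\phi'))$. Then $2d^+(\phi,\phi')=d_1(\phi,\phi')+E(\phi)-E(\phi')$, where $d_1$ is a metric \cite{DDL}. So $d^+$ satisfies the triangle inequality. Concavity of $E$ and the inequality $\MA(P)\le1_{\{P=\phi\}}\MA(\phi)+1_{\{P=\phi'\}}\MA(\phi')$ give
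$$d^+(\phi,\phi')\le\int(\phi-\phi')_+\MA(\phi').$$
As $d^+(\psi,\phi_0)=0$, every partition $0=t_0<t_1<\dots<t_k=T$ yields
$$d^+(\psi+\lambda T,\phi_T)\le\sum_i\int\big(\lambda(t_{i+1}-t_i)-\phi_{t_{i+1}}+\phi_{t_i}\big)_+\MA(\phi_{t_{i+1}}).$$
Refine the partition of $[t_1,T]$, and then let $t_1\to0$. The measures have uniformly small mass near the singular set, so the sum tends to the right side of \eqref{convex}.

Next let $\gamma_t$ be the geodesic from $\psi$ to $P(\psi+\lambda T,\phi_T)$. It lies below both $\psi+\lambda t$ and $\psi_t$. The energy is concave, and it is affine along geodesics. Hence
$$\frac{E(\gamma_T)-E(\psi)}T=\frac{E(\gamma_t)-E(\psi)}t\le\int\min\Big(\lambda,\frac{\psi_t-\psi}t\Big)\MA(\psi).$$
Letting $t\to0$, we see that $d^+(\psi+\lambda T,\phi_T)$ is at least the left side of \eqref{convex}.
\end{proof}

Along the flow, $\int e^{-\dot\phi}\MA=1$ and $\dot L=-H$. So Lemmas \ref{mono} and \ref{action} give, for all bounded psh $\psi$ and all $T>0$,
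\begin{equation}\label{decay}
H(\phi_T)\le\frac1T\int_0^TH(\phi_t)dt\le H(\psi)+\frac{\osc(\psi-\phi_0)}T .
\end{equation}
Taking $\psi=\phi_0$ shows that $H(\phi_t)$ is non-increasing on $[0,\infty)$.

\section{$\mathbb Q$-Fano varieties near the optimal degeneration}

In this section, we recall the optimal degeneration. We then prove uniform estimates on the nearby degenerations of $X$, and show that $(X_\infty,\omega_\infty)$ is isolated among their solitons with the same value of $H$.

\subsection{The optimal degeneration}
Let $R(Y)=\bigoplus_{m\in l\mathbb N}R_m$, where $R_m=H^0(Y,-mK_Y)$ and $l$ is sufficiently divisible. Filtrations of $R(Y)$ are decreasing, multiplicative and linearly bounded. For a filtration $\cG$, let $\Dh_\cG$ be the limit distribution of its jumping numbers on $R_m$, divided by $m$. Let $I_{m,\lambda}$ be the base ideal of $\cG^\lambda R_m$. Put
$$\mathbf L(\cG)=\sup\big\{x\mid\sup_m m\,{\rm lct}(Y;I_{m,xm})\ge1\big\},\qquad \mathbf H(\cG)=\mathbf L(\cG)+\log\int e^{-\lambda}\Dh_\cG .$$
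The distance $d_1(\cG,\cG')$ is the limit of the averages of $m^{-1}|{\rm ord}_\cG s_i-{\rm ord}_{\cG'}s_i|$ over bases $\{s_i\}$ of $R_m$ compatible with both filtrations.

A vector field $\eta$ given by a real cocharacter of a torus acting on $Y$ has real weights on $R(Y)$ for the canonical lifting. These weights define a filtration $\cF_\eta$ with $\mathbf L(\cF_\eta)=0$. If $\phi$ is invariant under the compact torus and $\theta$ is the potential of $\eta$ with $\int\theta\mu_\phi=0$, then $\theta_*\MA(\phi)=\Dh_{\cF_\eta}$ \cite{BW}. For a soliton $(\phi,\eta)$ we have $\theta=u+H(\phi)$, and therefore
\begin{equation}\label{Hsol}
H(\phi)=-\mathbf H(\cF_\eta).
\end{equation}

\begin{thm}[\cite{HL,HL2,BLXZ,BW}]\label{alg}
\begin{enumerate}
\item There is a quasi-monomial valuation $v$ on $X$, possibly trivial, such that the filtration $\cF^\lambda R_m=\{s\mid v(s)\ge\lambda+mA_X(v)\}$ minimizes $\mathbf H$ and has $\mathbf L(\cF)=0$. Here $A_X$ is the log discrepancy. Moreover ${\rm gr}_\cF R(X)=R(\bar X_\infty)$ for a $\mathbb Q$-Fano variety $\bar X_\infty$. Its grading is the weight grading of a vector field $\xi$, and $(\bar X_\infty,\xi)$ is K-semistable.
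\item Up to isomorphism, there is a unique K-polystable center $(X_\infty,\xi)$ of a $\xi$-equivariant special degeneration of $(\bar X_\infty,\xi)$. It carries a KR soliton $\omega_\infty=dd^c\phi_\infty$, where $\phi_\infty$ is bounded and is smooth on $X_\infty^{\reg}$.
\item Suppose that $Y$ carries a KR soliton with vector field $\eta$. Then $(Y,\eta)$ is K-polystable, ${\rm Aut}(Y,\eta)$ is reductive, and the soliton is unique up to ${\rm Aut}(Y)$. The filtration $\cF_\eta$ minimizes $\mathbf H$, and every minimizer is at $d_1$-distance zero from a translate of $\cF_\eta$.
\end{enumerate}
\end{thm}

For (1) and (2), see \cite[Theorems 1.1--1.3]{BLXZ} and \cite[Theorems 1.2, 1.3]{HL}. In (3), uniqueness and reductivity are from \cite{BW}, and the last assertion is the strict convexity of $\mathbf H$ proved in \cite[Section 3]{BLXZ}.

Put $H_*=-\mathbf H(\cF)$. By \eqref{Hsol}, $H_*=H(\phi_\infty)$. We fix $l$ such that $-lK$ is Cartier on $X$, $\bar X_\infty$ and $X_\infty$, their rings are generated by $R_l$, and both degenerations take place in $\mathbb P^N$, where $N+1=\dim R_l$.

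\begin{prop}\label{lower}
There is a constant $A$ such that every bounded psh metric $\psi$ on $-K_X$ satisfies $H(\psi)\ge H_*$ and
$$\int\big(\MA(\psi)-A\mu_\psi\big)_+\le A\sqrt{H(\psi)-H_*}.$$
\end{prop}

\begin{proof}
Choose a basis $\{s_i\}$ of $R_l$ compatible with $\cF$, with jumping numbers $\lambda_i$. Put $\phi_t=l^{-1}\log\sum e^{\lambda_it}|s_i|^2$. The images of $X$ under $[e^{\lambda_it/2}s_i]$ converge to $\bar X_\infty$, and $\dot\phi_t$ is the pull-back of $\theta=\sum\lambda_i|z_i|^2/(l|z|^2)$. Hence $\dot\phi_t$ is uniformly bounded and
$$\int e^{-\dot\phi_t}\MA(\phi_t)\longrightarrow\frac1V\int_{\bar X_\infty}e^{-\theta}\FS^n=\int e^{-\lambda}\Dh_\cF=e^{-H_*}.$$

On a suitable log resolution, $v$ is monomial with weights $a_j$ in local coordinates $x_j$. In a small chart, consider the region $\{|x_j|^2\le e^{-a_jt},\ \forall j\}$. On it $|s_i|^2\le Ce^{-v(s_i)t}$, and so $\phi_t\le\phi_0-A_X(v)t+C$. The region has $e^{-\phi_0}$-measure at least $ce^{-A_X(v)t}$. Thus $L(\phi_t)\le C$.

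Lemma \ref{action} now gives probability measures $\nu_T$ with
$$\limsup_{T\to\infty}\Ent(\mu_\psi|\nu_T)\le H(\psi)-H_*.$$
The bound on $f$ shows that $\MA(\psi)\le A\nu_T$ for large $T$, with $A$ independent of $\psi$. Both claims follow from Pinsker's inequality $\int(\nu_T-\mu_\psi)_+\le\Ent(\mu_\psi|\nu_T)^{1/2}$.
\end{proof}

\subsection{Uniform estimates in the Hilbert scheme}
Let $\bar\cZ$ be the closure of the ${\rm GL}(N+1)$-orbit of $[X]$ in the Hilbert scheme. Let $\cZ\subset\bar\cZ$ consist of the varieties which are klt, projectively normal, and not contained in a hyperplane. It contains $[X_\infty]$.

The locus of normal varieties in $\bar\cZ$ is open. Let $S$ be a resolution of it and $q:\mathcal Y\to S$ the induced family. The divisor class $lK_{\mathcal Y/S}+\mathcal O(1)$ on the normal variety $\mathcal Y$ is trivial on the generic fiber. Since all fibers are integral, it is pulled back from $S$. Thus $-lK_{\mathcal Y/S}\sim\mathcal O(1)$ locally over $S$. By inversion of adjunction and Kawamata-Viehweg vanishing, $\cZ$ is open in $\bar\cZ$. We replace $S$ by the preimage of $\cZ$. Each $Y\in\cZ$ is then a $\mathbb Q$-Fano variety embedded by $|-lK_Y|$, and the spaces $R_m(Y_s)$ form vector bundles over $S$.

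For $Y\in\cZ$, let $\phi_Y$ be the metric on $-K_Y$ with curvature $\FS$ such that $\mu_Y=e^{-\phi_Y}$ has mass one. We write $\MA(\varphi)$ for $\MA(\phi_Y+\varphi)$. If $Y_j\to Y$ in $\cZ$, then each relatively compact open subset of $Y^{\reg}$ has embeddings into $Y_j^{\reg}$, for large $j$, which converge smoothly to the inclusion. We use them to compare tensors.

Estimates of the following kind were proved for one-parameter families in \cite{DGG}. We need them over a base of any dimension.

\begin{lem}\label{family}
If $Y_j\to Y$ in $\cZ$, then $\mu_{Y_j}\to\mu_Y$ smoothly on compact subsets of $Y^{\reg}$. For each compact $\mathcal K\subset\cZ$, there are $\alpha,C>0$ such that
\begin{equation}\label{alpha}
\int_Y(\mu_Y/\FS^n)^\alpha\mu_Y\le C,\qquad\int_Ye^{-\alpha(\varphi-\sup\varphi)}\mu_Y\le C
\end{equation}
for all $Y\in\mathcal K$ and all $\FS$-psh functions $\varphi$ on $Y$.
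\end{lem}

\begin{proof}
The statements are local on $S$. After shrinking $S$, we have a linear projection $p$ to $\mathbb P^n$ whose center misses all fibers, and a trivialization of $lK_{\mathcal Y/S}+\mathcal O(1)$. The trivialization defines measures $\nu_s$ proportional to $\mu_{Y_s}$. It also turns the $l$-th power of the Jacobian of $p$ into a section $J$ of $\mathcal O(l(n+1)-1)$, and $p^*\FS^n$ is comparable to $|J|^{2/l}\nu_s$. The section $J$ vanishes identically on no fiber. Shrinking $S$ again, we fix a rational $\epsilon>0$ such that all pairs $(Y_s,\epsilon\,{\rm div}J)$ are klt.

\emph{Step 1. The integral $I(s)=\int_{Y_s}|J|^{-2\epsilon}\nu_s$ is locally bounded.}
We use weak toroidalization \cite[Theorem 2.1]{AK}, \cite[Theorem 1.1]{ADK}. After modifying $S$ and pulling back $\mathcal Y$, it provides a simple normal crossing divisor $\Xi\subset S$ and a log resolution $\mathcal W$ of the pair
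\begin{equation}\label{pair}
(\mathcal Y,\ \epsilon\,{\rm div}J+q^*\Xi)
\end{equation}
such that $\mathcal W\to S$ is toroidal. In suitable local coordinates this map is monomial, with exponent matrix $\mathsf A$ of full rank. The boundary of $\mathcal W$ is $z_1\cdots z_a=0$, and the other coordinates are close to $1$. Let $c_j$ be the log discrepancy of $\{z_j=0\}$ for \eqref{pair}, and put $x_j=-\log|z_j|^2$. For general $s$, the contribution of the chart to $I(s)$ is at most a constant times
\begin{equation}\label{trop}
\int_{\{\mathsf Ax=y\}\cap Q}e^{-\sum_{j\le a}c_jx_j}dx,\qquad Q=[0,\infty)^a\times[-1,1]^{\dim\mathcal W-a},
\end{equation}
where $y$ depends on $s$.

For $0\ne w\in\mathbb Z^a_{\ge0}$, the monomial valuation $v_w$ has log discrepancy $\sum c_jw_j$. If $\mathsf Aw=0$, its center dominates $S$, so this number is positive. Otherwise $v_w$ restricts to $k\,{\rm ord}_D$, where $D$ is a divisor on a toroidal blow-up of $S$, and $k,D$ depend only on $\mathsf Aw$. Base change by this blow-up is crepant for \eqref{pair}. Over the generic point of $D$, the new pair is plt by inversion of adjunction. So $\sum c_jw_j\ge0$, with equality only if $v_w=k\,{\rm ord}_{q^*D}$.

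Hence all $c_j\ge0$. Moreover, with $I_0=\{j\le a\mid c_j=0\}$, the matrix $\mathsf A$ is injective on $\mathbb Z_{\ge0}^{I_0}$, and therefore on $\mathbb R^{I_0}$. So forgetting the coordinates in $I_0$ is injective on $\{\mathsf Ax=y\}$, with Jacobian independent of $y$. The integrand in \eqref{trop} decays exponentially in the remaining coordinates. Thus \eqref{trop} is bounded uniformly in $y$. Properness bounds $I(s)$ locally for general $s$, and Fatou's lemma extends the bound to all $s$.

\emph{Step 2.} By Step 1, the densities $\nu_s/p^*\FS^n$ are locally uniformly bounded in $L^{1+l\epsilon}(p^*\FS^n)$. The measures $p^*\FS^n$ have constant mass. So no $\nu_s$-mass escapes to the singular set, and $\nu_s(Y_s)$ is continuous in $s$. This proves the convergence of $\mu_{Y_j}$. Since $p^*\FS\le C\FS$, it also proves the first bound in \eqref{alpha}.

\emph{Step 3.} The forms $\FS$ and $p^*\FS$ differ by $dd^c$ of a uniformly bounded function. So we may take $\varphi$ to be $p^*\FS$-psh with $\sup\varphi=0$. Let $\varphi^{\max}$ and $p_*\varphi$ be the maximum and the sum of $\varphi$ over the fibers of $p$. They are $\FS$-psh and $(\deg p)\FS$-psh on $\mathbb P^n$, respectively.

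We claim that $\sup p_*\varphi\ge-C$. Consider a sequence $(Y_j,\varphi_j)$ with $Y_j\to Y$, and a closed ball in $\mathbb P^n$ over which $Y$ is unramified. Since $\sup\varphi_j^{\max}=0$, the functions $\varphi_j^{\max}$ are bounded in $L^1$. So no subsequence of $\varphi_j$ tends to $-\infty$ on all sheets over the ball. As $Y^{\reg}$ is connected, $\varphi_j$ is bounded in $L^1_{loc}(Y^{\reg})$. The claim follows.

Now $\varphi\ge p^*p_*\varphi$, and the $\alpha$-invariant of $\mathbb P^n$ is positive. Hence $\int e^{-\alpha'\varphi}p^*\FS^n\le C$ for some $\alpha'>0$. Step 2 and H\"older's inequality give the second bound.
\end{proof}

\begin{lem}\label{kol}
Let $Y\in\mathcal K$, and let $\varphi$ be bounded and $\FS$-psh with $\sup\varphi=0$. Suppose that $\MA(\varphi)\le(g+g')\mu_Y$, where $g,g'\ge0$, $\|g\|_{L^2(\mu_Y)}\le B$, $g'$ is bounded, and $\int g'\mu_Y=\epsilon^n\le2^{-n}$.
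\begin{enumerate}
\item If $\epsilon=0$, then $\varphi\ge-C(\mathcal K,B)$.
\item If $p>0$ and $p\epsilon\le\alpha$, then $\int e^{-p\varphi}\mu_Y\le C(\mathcal K,B,p)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is Ko\l odziej's estimate. By \cite[Theorem A]{DGG}, its constant depends only on $n$, $B$ and the constants in \eqref{alpha}.

For (2) we use envelopes, following Guedj-Lu \cite{GL}. Assume $\epsilon>0$. By \cite{EGZ}, there is a bounded $w$ with $\MA(w)=\epsilon^{-n}g'\mu_Y$ and $\sup w=0$. Let $\psi$ be the $\FS$-psh envelope of $(\varphi-\epsilon w)/(1-\epsilon)$. The measure $\MA(\psi)$ is carried by the contact set $D=\{(1-\epsilon)\psi+\epsilon w=\varphi\}$ \cite{GLZ}. On $D$,
$$(1-\epsilon)^n\MA(\psi)+\epsilon^n\MA(w)\le\MA((1-\epsilon)\psi+\epsilon w)\le\MA(\varphi).$$
Thus $\MA(\psi)\le2^n1_Dg\mu_Y$. This gives $\osc\psi\le C$ by (1), and also $\mu_Y(D)\ge(2^nB)^{-2}$. By \eqref{alpha}, $D$ contains a point where $\varphi\ge-C$. At that point $\psi\ge-2C$. Hence $\varphi\ge\epsilon w-C'$ everywhere, and we apply \eqref{alpha} to $w$.
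\end{proof}

\subsection{An algebraic lemma}
A bounded psh metric $\phi$ gives the norm $\int|s|^2e^{-l\phi}\mu_\phi$ on $R_l$. We call an embedding \emph{$\phi$-orthonormal} if its coordinates are orthonormal for this norm, up to a common factor. It is unique up to ${\rm U}(N+1)$. From now on, $X_\infty$ is embedded $\phi_\infty$-orthonormally. Fix a ${\rm U}(N+1)$-invariant distance on the Hilbert scheme, and let ${\rm d}(Y)$ be the distance from $[Y]$ to ${\rm U}(N+1)\cdot[X_\infty]$.

\begin{lem}\label{isol}
There is $\delta>0$ such that $\mathcal K=\{Y\in\bar\cZ\mid{\rm d}(Y)\le\delta\}$ lies in $\cZ$ and has the following property. Suppose that $Y\in\mathcal K$ is embedded $\phi$-orthonormally, where $\phi$ is a KR soliton with $H(\phi)=H_*$. Then $(Y,\omega_\phi)$ is a unitary translate of $(X_\infty,\omega_\infty)$.
\end{lem}

\begin{proof}
By uniqueness of solitons, it suffices to show that $Y\cong X_\infty$. We will use the following standard fact:
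\begin{equation}\label{incl}
d_1(\cG,\cG')=0\ \text{ and }\ {\rm gr}_{\cG'}R\text{ is a domain}\quad\Longrightarrow\quad\cG\subset\cG'.
\end{equation}
Indeed, suppose that ${\rm ord}_\cG s>{\rm ord}_{\cG'}s$ for some $s$. Non-zero elements of $s^{ak}R_{kl}$ have ${\rm ord}_\cG\ge ak\,{\rm ord}_\cG s-Ck$ and ${\rm ord}_{\cG'}\le ak\,{\rm ord}_{\cG'}s+Ck$. Fix $a$ large and let $k\to\infty$. These subspaces occupy a positive proportion of their graded pieces, so $d_1(\cG,\cG')>0$.

\emph{Step 1. For small $\delta$, the weights of the soliton field $\eta$ on each $R_m(Y)$ are the jumping numbers of $\cF$ on $R_m(X)$, with multiplicities.}
Consider a sequence $(Y_k,\eta_k)$ as in the lemma with ${\rm d}(Y_k)\to0$. The Killing field ${\rm Im}\,\eta_k$ acts unitarily. After unitary changes and passing to a subsequence, $\eta_k$ is diagonal and $Y_k\to X'\cong X_\infty$. Only finitely many subgroups of the diagonal torus occur as stabilizers of Hilbert points. So we may assume that the stabilizers of the $Y_k$ in this torus have the same identity component $\mathbf T$. Then $\mathbf T$ preserves $X'$.

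For large $k$, the point $[Y_k]$ is joined to $[X']$ by an irreducible curve in the fixed locus $\cZ^{\mathbf T}$. A finite smooth cover of the curve lifts to $S$. Over it, the spaces $R_m$ form $\mathbf T$-equivariant vector bundles for the canonical lifting. Hence $\eta_k$ has the same weights on $R_m(Y_k)$ and on $R_m(X')$, for every $m$. By \eqref{Hsol}, the filtration $\cF_{\eta_k}$ of $R(X')$ has $\mathbf H=-H_*$, so it is a minimizer. By Theorem \ref{alg}(3) and \eqref{incl}, applied in both directions, it is a translate of $\cF_\xi$. Both filtrations have $\mathbf L=0$, so they are equal. This proves Step 1.

\emph{Step 2. The filtration $\cF$ specializes to $\cF_\eta$.}
Specialization of optimal filtrations is an idea from \cite{BHLX}. Choose copies $X_j$ of $X$ converging to $Y$, and lift them to a convergent sequence in $S$. Transport $\cF$ to $R(X_j)$. Flag varieties are compact, so a diagonal subsequence converges to a filtration $\cG$ of $R(Y)$ with the same jumping numbers as $\cF$. Lower semicontinuity of log canonical thresholds gives $\mathbf L(\cG)\le\mathbf L(\cF)=0$. Hence
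$$\mathbf H(\cG)\le-H_*=\mathbf H(\cF_\eta),$$
and $\cG$ is at distance zero from a translate of $\cF_\eta$. By Step 1, $\Dh_\cG=\Dh_{\cF_\eta}$, so the translation is zero. Then $\cG\subset\cF_\eta$ by \eqref{incl}. By Step 1 the dimensions agree, so $\cG=\cF_\eta$.

\emph{Step 3.} Identify the spaces ${\rm gr}_\cF R_l(X_j)$ and ${\rm gr}_\cG R_l(Y)$ with one graded vector space $W$, compatibly with the limit. For each $d$, the surjections ${\rm Sym}^dW\to{\rm gr}_\cF R_{dl}(X_j)$ converge to the map
$${\rm Sym}^dW\to{\rm gr}_\cG R_{dl}(Y)\cong R_{dl}(Y).$$
This map is surjective since $Y$ is projectively normal. So the kernels converge. It follows that a copy of $(Y,\eta)$ lies in the closure of the orbit of $[\bar X_\infty]$ under the centralizer of $\xi$ in ${\rm GL}(W)$.

We conclude as in \cite{CSW}. The stabilizer of this copy is reductive by Theorem \ref{alg}(3). By Luna's slice theorem \cite[Proposition 1]{Don}, the copy is the limit of a point of the orbit under a one-parameter subgroup of the centralizer. So $(Y,\eta)$ is a K-polystable equivariant special degeneration of $(\bar X_\infty,\xi)$. Theorem \ref{alg}(2) gives $Y\cong X_\infty$.
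\end{proof}

\section{Convergence on the regular part}

In this section, we prove parts (1) and (2) of Theorem \ref{main}. We keep $\delta$ and $\mathcal K$ from Lemma \ref{isol}.

Let $\phi$ be a bounded psh metric on $-K_X$, and let $Y$ be the image of a $\phi$-orthonormal embedding. Write $\mu_\phi=e^{-\varphi}\mu_Y$. Similarly write $\mu_{\phi_\infty}=e^{-\varphi_\infty}\mu_{X_\infty}$. We measure the distance from $\phi$ to the soliton by
$$\Gamma(\phi)=\max\Big\{\frac{{\rm d}(Y)}\delta,\ \Big|\int_Ye^{-2\varphi}\mu_Y-\int_{X_\infty}e^{-2\varphi_\infty}\mu_{X_\infty}\Big|\Big\}.$$
This quantity is continuous under bounded pointwise convergence on $X^{\reg}$.

Call $\phi$ \emph{admissible} if it is a smooth psh metric, or a positive time slice of a solution of \eqref{flow}. Then $\MA(\phi)/\mu_\phi$ is bounded, and the flow starts or continues from $\phi$.

\subsection{Compactness near the soliton}

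\begin{prop}\label{key}
Let $\phi^j$ be admissible metrics with $\Gamma(\phi^j)\le1$ and $H(\phi^j)\to H_*$. Then $\Gamma(\phi^j)\to0$.

Moreover, normalize $L(\phi^j)=0$, and let $Y_j$ be the image of a $\phi^j$-orthonormal embedding. Write the flow from $\phi^j$ as $\phi_{Y_j}+\varphi_j(\tau)$, with curvature $\omega_j(\tau)$. On each $[a,b]\subset(0,\infty)$ we have, for large $j$,
\begin{equation}\label{bounds}
|\varphi_j|+|\dot\varphi_j|\le C,\qquad\FS\le C\omega_j(\tau).
\end{equation}
After unitary changes and passing to a subsequence, $Y_j\to X_\infty$ and $\omega_j(\tau)\to\sigma_\tau^*\omega_\infty$ smoothly on compact subsets of $X_\infty^{\reg}\times(0,\infty)$. Here $\sigma_\tau$ is the flow of ${\rm Re}\,\xi$.
\end{prop}

\begin{proof}
\emph{Step 1. The initial time.} We have $Y_j\in\mathcal K$, $\int e^{-\varphi_j(0)}\mu_{Y_j}=1$ and $\int e^{-2\varphi_j(0)}\mu_{Y_j}\le C$. By the Cauchy-Schwarz inequality, the set $\{\varphi_j(0)\le\log2\}$ has measure at least $1/(4C)$. So \eqref{alpha} gives $0\le\sup\varphi_j(0)\le C'$. By Proposition \ref{lower}, Lemma \ref{kol} applies with $g=Ae^{-\varphi_j(0)}$ and $\epsilon\to0$. Hence
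\begin{equation}\label{Lp}
\limsup_{j\to\infty}\int e^{-p\varphi_j(0)}\mu_{Y_j}<\infty\qquad\text{for every }p>0 .
\end{equation}

\emph{Step 2. The potentials.} Let $L_j(\tau)$ be the value of $L$ along the flow. Since $\dot L=-H$, we have $-C\tau\le L_j(\tau)\le0$. Put
$$y=\log(\MA(\varphi_j)/\mu_{Y_j})=\dot\varphi_j-\varphi_j+L_j.$$
Jensen's inequality gives $\int y\,\mu_{Y_j}\le0$. So $\frac d{d\tau}\int\varphi_j\mu_{Y_j}\le\int\varphi_j\mu_{Y_j}+C\tau$. With \eqref{alpha}, this gives $\varphi_j\le C$ on bounded time intervals.

Next, $\dot y=\Delta u\le n/(1-e^{-\tau})$. Hence $y(\tau)\le y(s)+n\log\frac{e^\tau-1}{e^s-1}$ for $0<s<\tau$. Multiply by $e^{-s}$ and integrate over $(0,\tau)$. For $\tau\in[a,b]$ we get
$$(1-e^{-\tau})y(\tau)\le e^{-\tau}\varphi_j(\tau)-\varphi_j(0)+C\le C'-\varphi_j(0).$$
By \eqref{Lp}, $e^{y(\tau)}$ is bounded in $L^2(\mu_{Y_j})$. Lemma \ref{kol}(1) and the bound on $L_j$ give $|\varphi_j|\le C$ on $[a,b]$. By \eqref{evol}, $\ddot\varphi_j\le\dot\varphi_j+C$ there. Since $[a,b]$ is arbitrary, \eqref{semi} bounds $\dot\varphi_j$.

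\emph{Step 3. The metrics.} Put $h={\rm tr}_{\omega_j}\FS$. The parabolic Schwarz lemma gives $\Box\log h\le C_0h$, where $C_0$ depends only on the curvature of $(\mathbb P^N,\FS)$. Also $\Box\varphi_j=\dot\varphi_j-n+h$. So for suitable uniform constants $C_1,C_2$, the function
$$w=(\tau-a)\log h-C_1\varphi_j-C_2\tau$$
satisfies $\Box w\le0$ on $[a,b]$. For fixed $j$, Proposition \ref{weak}(3) bounds $w$ from above by a multiple of $-\rho$. Hence $e^{cw}\in L^1$ for small $c>0$. Lemma \ref{max}, applied to $cw$, gives $w\le\sup w(\cdot,a)\le C$. As $a>0$ is arbitrary, \eqref{bounds} is proved.

\emph{Step 4. The limit.} Pass to a subsequence with $Y_j\to Y\in\mathcal K$. By \eqref{bounds} and Lemma \ref{family}, the metrics $\omega_j(\tau)$ are uniformly equivalent to $\FS$ on compact subsets of $Y^{\reg}\times(0,\infty)$. By the interior estimates for the KR flow \cite{SW}, a subsequence of $\varphi_j$ converges smoothly there to a solution $\varphi(\tau)$ of \eqref{flow} on $Y$ satisfying \eqref{bounds}. Since $\mu_{Y_j}$ and $\mu_Y$ are probability measures, no mass is lost in the limit. Thus $L$ and $H$ converge for each $\tau>0$.

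Along the $j$-th flow, $H$ lies between $H_*$ and $H(\phi^j)$. So $H\equiv H_*$ on the limit flow. By Lemma \ref{mono}, this flow is a soliton moving by automorphisms of $Y$. In particular it extends to a soliton $\varphi(0)$ at $\tau=0$, which we normalize by $\int e^{-\varphi(0)}\mu_Y=1$.

It remains to compare $\varphi(0)$ with $\varphi_j(0)$. Along any of these flows, $\int u_+\mu\le\int e^u\mu=1$. So \eqref{evol} gives
$$\int|\dot\mu|=2\int(u+H)_+\mu\le2(1+H).$$
Hence the measures $\mu$ at times $0$ and $\tau$ differ by at most $C\tau$ in total variation, uniformly in $j$. It follows that $e^{-\varphi_j(0)}\to e^{-\varphi(0)}$ in $L^1_{loc}(Y^{\reg})$. By \eqref{Lp},
\begin{equation}\label{conv}
\int_{Y_j}Fe^{-p\varphi_j(0)}\mu_{Y_j}\longrightarrow\int_YFe^{-p\varphi(0)}\mu_Y\qquad\text{for all }F\in C^0(\mathbb P^N),\ p>0 .
\end{equation}
Taking $F=z_i\bar z_k/|z|^2$ and $p=l+1$, we see that $Y$ is embedded orthonormally for the soliton $\varphi(0)$. By Lemma \ref{isol}, $(Y,\varphi(0))$ is a unitary translate of $(X_\infty,\varphi_\infty)$. Taking $F=1$ and $p=2$ in \eqref{conv}, we get $\Gamma(\phi^j)\to0$ along the subsequence. The argument applies to every subsequence, so the proposition follows.
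\end{proof}

\subsection{Deformation of the initial metric}

\begin{lem}\label{start}
For every $\kappa>0$, there is a smooth psh metric $\psi$ on $-K_X$ with $H(\psi)<H_*+\kappa$ and $\Gamma(\psi)<1$.
\end{lem}

\begin{proof}
Take an $\FS$-psh function $\rho_0\le0$ on $\mathbb P^N$ with logarithmic poles along the singular set of $X_\infty$ and smooth elsewhere. On $X_\infty$, define the regularized maximum
$$\psi_\epsilon=\widetilde{\max}\big\{(1-2\epsilon)\varphi_\infty+\epsilon\rho_0,\ -\|\varphi_\infty\|_\infty-3\big\}.$$
These functions are uniformly bounded, and they tend to $\varphi_\infty$ on $X_\infty^{\reg}$ as $\epsilon\to0$. They satisfy $\FS+dd^c\psi_\epsilon\ge\epsilon\FS$. On $\{\epsilon\rho_0>-1\}$ they also satisfy $\FS+dd^c\psi_\epsilon\ge(1-2\epsilon)\omega_\infty$. By \eqref{alpha}, the complement of this set has measure at most $Ce^{-\alpha/\epsilon}$. On the complement, the integrand of $H(\psi_\epsilon)$ is at most
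\begin{equation}\label{integrand}
C+n\log(1/\epsilon)+\log(\mu_{X_\infty}/\FS^n).
\end{equation}
The first bound in \eqref{alpha} now gives $\limsup_{\epsilon\to0}H(\psi_\epsilon)\le H(\phi_\infty)=H_*$.

The function $\psi_\epsilon$ is constant near the singular set. So it extends to a smooth function on $\mathbb P^N$ with the same property. Let $X_j\to X_\infty$ be copies of $X$. For large $j$, we have $\FS+dd^c\psi_\epsilon\ge\frac\epsilon2\FS$ on $X_j$. Put $\psi_{\epsilon,j}=\phi_{X_j}+\psi_\epsilon$. The analogue of \eqref{integrand} holds on all of $X_j$, so Lemma \ref{family} gives $\limsup_jH(\psi_{\epsilon,j})\le H(\psi_\epsilon)$.

Let $j\to\infty$ and then $\epsilon\to0$. The Gram matrix of the coordinates for $\psi_{\epsilon,j}$, suitably scaled, tends to the identity. So a $\psi_{\epsilon,j}$-orthonormal embedding differs from $X_j$ by a matrix tending to the identity. Hence $\Gamma(\psi_{\epsilon,j})\to0$.
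\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1) and (2)]
By Propositions \ref{lower} and \ref{key}, there is $\kappa>0$ such that
\begin{equation}\label{gap}
\phi\text{ is admissible and }H(\phi)<H_*+\kappa\quad\Longrightarrow\quad\Gamma(\phi)\ne1 .
\end{equation}
Take $\psi$ from Lemma \ref{start}. For $0\le s\le1$, let $\phi^s_t$ be the flow starting from $(1-s)\psi+s\phi_0$. By \eqref{decay}, there is $T$ such that $H(\phi_t^s)<H_*+\kappa$ on the connected set
$$\{(s,t)\mid s=0\ \text{ or }\ t\ge T\}.$$
On this set $\Gamma(\phi^s_t)$ is continuous, by Proposition \ref{weak}, and it is less than $1$ at $(0,0)$. By \eqref{gap}, it is less than $1$ everywhere. In particular, $\Gamma(\phi_t)<1$ for all $t\ge T$. Also $H(\phi_t)\to H_*$, by \eqref{decay} and Lemma \ref{start}.

Let $t_j\to\infty$, and apply Proposition \ref{key} to $\phi^j=\phi_{t_j-1}$. Along a subsequence, the Gram matrices at $\tau=1$ converge to a positive definite matrix. So the $\phi_{t_j}$-orthonormal embeddings can be taken to be $g_jY_j$ with $g_j\to g\in{\rm GL}(N+1)$. The limit $g$ embeds $(X_\infty,\sigma_1^*\omega_\infty)$ orthonormally. After a unitary change, it therefore maps this soliton to $(X_\infty,\omega_\infty)$. With these embeddings $\Phi_{t_j}$, the bounds in (1) hold, $\Phi_{t_j}(X)\to X_\infty$, and
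\begin{equation}\label{spacetime}
\omega_{t_j+\tau}\to\sigma_\tau^*\omega_\infty\quad\text{smoothly on compact subsets of }X_\infty^{\reg}\times[-\tfrac12,0].
\end{equation}
Every sequence of times has such a subsequence. Hence (1) holds for large $t$, and the bases can be chosen so that (2) holds. On a bounded interval $[1,T']$, (1) follows from Proposition \ref{weak} and the argument of Step 3 above.
\end{proof}

\section{Gromov-Hausdorff convergence}

In this section, we prove Theorem \ref{main}(3). Integrals and $L^p$-norms are taken with respect to the Monge-Amp\`ere measure.

\subsection{Sobolev inequality}
Uniform Sobolev inequalities were derived from auxiliary Monge-Amp\`ere equations by Guo-Phong-Song-Sturm \cite{GPSS} and Guedj-T\^o \cite{GT}. We give a short proof for our family.

\begin{lem}\label{sob}
For the metrics $\omega_t$, $t\ge1$, and for $\omega_\infty$, there are uniform constants such that
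$$\|f\|^2_{L^{4n/(2n-1)}}\le C\int(|\partial f|^2+f^2)$$
for all bounded locally Lipschitz $f$ on the regular locus, and ${\rm vol}\,B(x,r)\ge cr^{4n}$ for $r\le1$. In particular, the completions are compact and have uniformly bounded diameter.
\end{lem}

\begin{proof}
Let $\phi$ be one of these metrics and $Y$ its orthonormal image. By Section 4, $Y$ stays in a compact subset of $\cZ$ and $\MA(\phi)\le C\mu_Y$. Let $W\ge0$ be bounded with $\int W^{2n}\le1$. Solve $\MA(\phi+w)=c'(1+W^n)\MA(\phi)$, where $c'\in[\frac12,1]$ normalizes the mass. By Lemma \ref{kol}(1), we may assume $|w|\le C$. The mixed Monge-Amp\`ere inequality \cite{Din} gives $n+\Delta w\ge W/2$ as measures. For $f$ smooth and compactly supported,
$$\int f^2e^w\Big(\frac W2-n\Big)\le\int f^2e^w\Delta w\le\int e^w\big(2|f||\partial f||\partial w|-f^2|\partial w|^2\big)\le\int e^w|\partial f|^2 .$$
Taking the supremum over $W$ gives the Sobolev inequality. Lemma \ref{cut} removes the condition on the support. The volume bound follows by the usual iteration with the functions $(r-d(x,\cdot))_+$. It implies the last assertion, since the total volume is fixed.
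\end{proof}

Let $t\ge2$ and $0<\tau\le\frac12$. Let $z\ge0$ be a bounded, locally Lipschitz weak subsolution of the heat equation on $X^{\reg}\times[t-\tau,t]$. By Lemma \ref{cut} and $\Delta u\le C$, we have $\frac d{dt}\int z^p+\int|\partial z^{p/2}|^2\le C\int z^p$ for $p\ge2$. Lemma \ref{sob} and Moser iteration then give
\begin{equation}\label{moser}
\sup z(\cdot,t)\le C(\tau)\|z(\cdot,t-\tau)\|_{L^2},
\end{equation}
with $C(\tau)$ independent of $t$.

\subsection{Gradient estimate for the heat equation}
To apply \eqref{moser} to a gradient, we must first know that the gradient is bounded near the singular set. For static metrics with Ricci curvature bounded below, this is part of the RCD property studied in \cite{GSS}. We have no such curvature bound, but the Ricci terms cancel along the flow.

\begin{prop}\label{heat}
Let $0<a<b$, and let $f\in C_c^\infty(X^{\reg})$ be real. Then there is a smooth real solution of $\Box F=0$ on $X^{\reg}\times[a,b]$ with $F(\cdot,a)=f$ and $|F|\le\sup|f|$, such that $|\nabla F|$ is a bounded weak subsolution of the heat equation.
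\end{prop}

\begin{proof}
\emph{Step 1. A complex solution.} Choose an ample divisor $D$ containing the singular set. Exhaust the affine manifold $X\setminus D$ by relatively compact, smooth, strictly pseudoconvex domains $\Omega$. On $\Omega$, consider the forms $\mathcal E_t(F,G)=\int_\Omega\langle\bar\partial F,\bar\partial G\rangle$. Their domain $\mathcal D=\{F\in L^2\mid\bar\partial F\in L^2\}$ is independent of $t$. We solve
$$\int_\Omega\dot F\,\bar G+\mathcal E_t(F,G)=0\quad\text{for all }G\in\mathcal D,\qquad F(\cdot,a)=f,$$
by Galerkin's method, using subspaces which contain $f$. The approximations satisfy $\frac d{dt}\|\bar\partial F\|^2+2\|\dot F\|^2=\dot{\mathcal E}_t(F,F)$, and they converge strongly in $L^2([a,b],\mathcal D)$. So the solution satisfies, for almost all $t$,
\begin{equation}\label{energy}
\|\bar\partial F\|^2(t)+2\int_a^t\|\dot F\|^2ds\le\|\bar\partial f\|^2+\int_a^t\dot{\mathcal E}_s(F,F)\,ds .
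\end{equation}
By the flow equation,
$$\dot{\mathcal E}_t(F,F)=\int_\Omega{\rm Ric}(\bar\partial F,\bar\partial F)+(\Delta u-1)|\bar\partial F|^2 .$$
For almost all $t$, the closed form $\bar\partial F$ lies in the domain of $\bar\partial^*$, and $\bar\partial^*\bar\partial F=-\dot F$. Since $\Omega$ is pseudoconvex, the Morrey-Kohn-H\"ormander formula gives
$$\|\nabla^{0,1}\bar\partial F\|^2+\int_\Omega{\rm Ric}(\bar\partial F,\bar\partial F)\le\|\dot F\|^2 .$$
Insert this in \eqref{energy}, and use $\Delta u\le C$ and Gronwall's lemma. Together with $\frac d{dt}\|F\|^2\le C\|F\|^2$, this bounds
\begin{equation}\label{four}
F,\qquad\dot F,\qquad\bar\partial F,\qquad\nabla^{0,1}\bar\partial F
\end{equation}
in space-time $L^2$, independently of $\Omega$.

A weak limit is a solution $F$ on $(X\setminus D)\times[a,b]$ with initial value $f$, for which all terms in \eqref{four} are in $L^2$. Inside $X^{\reg}$, the divisor $D$ locally admits cut-off functions whose gradients tend to zero in $L^2$. So the first order system $\bar\partial F=\zeta$, $\bar\partial^*\zeta=-\dot F$ holds across $D\cap X^{\reg}$. By parabolic regularity, $F$ is a smooth solution on $X^{\reg}\times[a,b]$.

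\emph{Step 2. Boundedness.} Let $U$ be either $F$ or $\bar\partial F$. In both cases $U$ and $\nabla^{0,1}U$ are in $L^2$. The Bochner formula along the flow gives
$$\Box|U|^2\le-|\nabla^{1,0}U|^2-|\nabla^{0,1}U|^2 .$$
For $c>0$, put $w=\log(c+|U|^2)$. Write $\partial|U|^2=P+Q$, where $P=\langle\nabla^{1,0}U,U\rangle$ and $Q=\langle U,\nabla^{0,1}U\rangle$. Then
$$e^{2w}\Box w\le|P+Q|^2-|P|^2-|Q|^2\le\min\big\{\tfrac12|P+Q|^2,\ 2|P+Q||Q|\big\}.$$
This is the hypothesis of Lemma \ref{max}, with $\beta=2|\nabla^{0,1}U|$. Hence $\sup|U|\le\sup|U(\cdot,a)|$. The same lemma applied to $\pm{\rm Im}F$ shows that $F$ is real. So $|\nabla F|$ is a constant multiple of $|\bar\partial F|$, and it is bounded. Finally $\Box e^{w/2}\le0$. Letting $c\to0$, we see that $|\nabla F|$ is a subsolution.
\end{proof}

\begin{proof}[Completion of proof of Theorem \ref{main}]
It suffices to treat a sequence $t_j\to\infty$ satisfying \eqref{spacetime}. Let $d_j$ and $d_\infty$ be the distances of $\omega_{t_j}$ and $\omega_\infty$ on the regular loci. For $x,y\in X_\infty^{\reg}$, let $x_j,y_j$ be the corresponding points of $X^{\reg}$. Smooth convergence gives $\limsup d_j(x_j,y_j)\le d_\infty(x,y)$. We prove the opposite inequality.

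Fix $\epsilon>0$. Smoothing $d_\infty(x,\cdot)$, we get a bounded smooth function $f$ on $X_\infty^{\reg}$ with $|\nabla f|\le1+\epsilon$ and $f(y)-f(x)\ge d_\infty(x,y)-\epsilon$. Take $\tau>0$ small and $k$ large. For large $j$, transplant the compactly supported function $(\chi_kf)\circ\sigma_{-\tau}$ to $X^{\reg}$. Let $F_j$ be the solution from Proposition \ref{heat} on $[t_j-\tau,t_j]$ with this initial value.

Put $z_j=(|\nabla F_j|-1-2\epsilon)_+$. By \eqref{spacetime} and Lemma \ref{cut},
$$\limsup_{j\to\infty}\|z_j(\cdot,t_j-\tau)\|_{L^2}\le C/k .$$
So \eqref{moser} gives $|\nabla F_j|\le1+3\epsilon$ on all of $X^{\reg}$ at time $t_j$, once $k$ and then $j$ are large.

On a fixed coordinate ball centered at $x$, the metrics and the Lipschitz constants of the initial values are uniformly controlled. Also $|F_j|\le\sup|f|$. Compare $F_j-f(\sigma_{-\tau}x)$ on this ball with the barriers $\pm(\epsilon+C_\epsilon|z|^2+C'_\epsilon(t-t_j+\tau))$. We get
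$$|F_j(x_j,t_j)-f(\sigma_{-\tau}x)|\le\epsilon+C'_\epsilon\tau,$$
where $C'_\epsilon$ is independent of $\tau$, $k$ and $j$. The same holds at $y$. Hence
$$(1+3\epsilon)\liminf_{j\to\infty}d_j(x_j,y_j)\ge f(\sigma_{-\tau}y)-f(\sigma_{-\tau}x)-2\epsilon-2C_\epsilon'\tau .$$
Letting $\tau\to0$ and then $\epsilon\to0$, we conclude that $d_j(x_j,y_j)\to d_\infty(x,y)$.

Finally, given $0<r\le1$, choose a compact set in $X_\infty^{\reg}$ whose complement has volume less than $cr^{4n}$. By Lemma \ref{sob} it is $r$-dense. Its image in $(X^{\reg},d_j)$ is also $r$-dense for large $j$, because the total volumes agree. Distances converge on a finite $r$-net of this compact set. This proves the Gromov-Hausdorff convergence.
\end{proof}

\section{Proof of Theorem \ref{sph}}

Let $X$ be a $\mathbf G$-spherical $\mathbb Q$-Fano variety. Each $R_m$ is a multiplicity free sum of irreducible modules $V_\lambda$ with $\lambda\in m\Delta_+$. A product $V_\lambda V_{\lambda'}$ involves only modules $V_{\lambda+\lambda'-\beta}$ with $\beta$ in the cone spanned by $\Sigma$. An element $\Lambda\in\mathcal V_{\mathbb R}$ defines the filtration $\cF_\Lambda$ with weight $\Lambda(\lambda-m\kappa_P)$ on $V_\lambda\subset R_m$. Its graded ring is obtained by keeping only the components of products with $\Lambda(\beta)=0$. Let $X_\Lambda$ be the corresponding center. We use three known facts.
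\begin{enumerate}
\item[(a)] $X_\Lambda$ is a $\mathbf G$-spherical $\mathbb Q$-Fano variety with the same $\Delta_+$ and $\kappa_P$ as $X$, and with spherical roots $\Sigma\cap\Lambda^\perp$. For integral $\Lambda$, it is the center of a special torus $\mathbb C^*$-degeneration \cite{Del,LL,WZ23}.
\item[(b)] The filtration $\cF$ in Theorem \ref{alg} is $\cF_{\Lambda_0}$, so $(\bar X_\infty,\xi)=(X_{\Lambda_0},\Lambda_0)$ \cite{LL}.
\item[(c)] Let $Y$ be a spherical $\mathbb Q$-Fano variety with the data $\Delta_+$ and $\kappa_P$, and suppose that $\Lambda_0$ vanishes on its spherical roots. Then $(Y,\Lambda_0)$ admits a KR soliton if and only if $\mathbf b-\kappa_P$ lies in the relative interior of the cone spanned by these roots \cite{Del,HL2,LLW}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{sph}]
The derivative of $\log\int_{\Delta_+}e^{\Lambda(\kappa_P-y)}\pi\,dy$ at $\Lambda_0$ in a direction $\Lambda'$ is $-\Lambda'(\mathbf b-\kappa_P)$. By minimality, it is non-negative for $\Lambda'\in\mathcal V_{\mathbb R}$ and zero for $\Lambda'=\Lambda_0$. Hence
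$$\mathbf b-\kappa_P=\sum_{\gamma\in\Sigma}c_\gamma\gamma,\qquad c_\gamma\ge0,\qquad c_\gamma\Lambda_0(\gamma)=0 .$$
In particular $\Sigma_\infty\subset\Sigma\cap\Lambda_0^\perp$.

Since $\Sigma$ is linearly independent, there are integral elements $\tilde\Lambda\in\mathcal V_{\mathbb R}$ with $\Sigma\cap\tilde\Lambda^\perp=\Sigma_\infty$. Fix one. For $\beta$ in the cone spanned by $\Sigma$, the equality $\tilde\Lambda(\beta)=0$ implies $\Lambda_0(\beta)=0$. By the description of the graded rings, $(X_{\Lambda_0})_{\tilde\Lambda}=X_{\tilde\Lambda}$. So by (a) and (b), $X_{\tilde\Lambda}$ is the center of a $\xi$-equivariant special degeneration of $\bar X_\infty$.

The spherical roots of $X_{\tilde\Lambda}$ are $\Sigma_\infty$, and $\mathbf b-\kappa_P$ is a combination of all of them with positive coefficients. By (c), $(X_{\tilde\Lambda},\xi)$ admits a KR soliton, so it is K-polystable. Theorem \ref{alg}(2) gives $X_\infty\cong X_{\tilde\Lambda}$. The convergence of the flow follows from Theorem \ref{main}.
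\end{proof}

\end{document}
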